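# The exponents 1/3 and 2/3 in the planar first passage percolation model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study undirected first passage percolation on ${\bf Z}^2$ with i.i.d. weights whose hazard rate is bounded above and below, for example exponential weights. The passage time over distance $n$ is predicted to fluctuate by $n^{1/3}$, and the optimal path to wander by $n^{2/3}$. We prove both predictions, up to powers of $\log n$ and with no hypothesis on the limit shape, in infinitely many directions. There is such a direction in every boundary arc of the shape that is not a line segment. In these directions the boundary leaves its tangent quadratically, again up to logarithms. We also prove the two lower bounds, $\chi\ge 1/3$ and $\xi\ge 2/3$, in Lebesgue almost every direction. The proof cuts the lattice along the interface between two competing infections and slides the two sides.

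## 1. Introduction of the model and statement of results.

Attach to the edges $e$ of ${\bf Z}^2$ independent weights $\omega_e$ with distribution $F$. The passage time $T(\gamma)$ of a path is the sum of its weights, and $T(z,z')$ is the least passage time of a path from $z$ to $z'$. This model is due to Hammersley and Welsh (1965). Throughout, $F$ has a density $f$ on $(0,\infty)$, and
$$0<\lambda_0\le \frac{f(t)}{1-F(t)}\le\lambda_1<\infty\qquad\text{for all }t>0.\tag{1.1}$$
Exponential weights, which give the Eden–Richardson growth model, satisfy (1.1). Optimal paths exist and are a.s. unique. The limit $\mu(u)=\lim T({\bf 0},nu)/n$ is a norm, and its unit ball is the limit shape. Put $\mu_1=\mu((1,0))$.

By the symmetries of the lattice we need only consider directions $u=(v,1)$ with $|v|\le1$. Write $T(nu)=T({\bf 0},(\lfloor vn\rfloor,n))$. Let $h_n(u)$ be the largest distance from the corresponding optimal path to the line ${\bf R}u$. The fluctuation exponent and the transversal exponent are
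$$\chi(u)=\liminf_{n}\frac{\log{\rm Var}\,T(nu)}{2\log n},\qquad \xi(u)=\inf\Big\{s:\liminf_n{\bf P}[h_n(u)\le n^s]>0\Big\}.$$
The prediction of Kardar, Parisi and Zhang (1986) is
$$\chi(u)=1/3,\qquad \xi(u)=2/3.\tag{1.2}$$

These values are known for exactly solvable directed models; see Johansson (2000) and Balázs, Cator and Seppäläinen (2006). Much less has been available for the undirected lattice. The variance is $O(n/\log n)$ (Benjamini, Kalai and Schramm (2003), Benaïm and Rossignol (2008)). Newman and Piza (1995) proved that it is at least $c\log n$, and that $\chi\ge1/8$ and $\xi\le3/4$ in directions of curvature. Zhang (2007) extended the last bound to general curvature exponents $\kappa^\pm(u)$. He conjectured that $\kappa^\pm=1/2$ and $\xi=2/3$ on the axis, and showed that (1.2) can fail when $F$ has a large atom at the bottom of its support. Licea, Newman and Piza (1996) obtained lower bounds on $\xi$. Chatterjee (2013) proved $\chi=2\xi-1$, assuming that the exponents exist in a strong sense.

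More recently, variance bounds of order $n^{1-\varepsilon}$ were obtained for isotropic models by Basu, Sidoravicius and Sly (2026) and Armstrong and Bou-Rabee (2026a). Armstrong and Bou-Rabee (2026b) obtained such a bound on the lattice under an unverified smoothness condition. OpenAI (2026) announced strict convexity and differentiability of the shape for exponential weights. To our knowledge, neither equality in (1.2) has been established in any direction under (1.1).

Our main result, Theorem 4, proves (1.2) in infinitely many directions. We state the results in the order in which they are proved. Write $\Lambda=\log n$, and let $A\lesssim B$ mean $A\le C\Lambda^CB$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$.

The first theorem describes the effect of moving the starting point of a path. Let $T_N$ be the passage time inside the strip ${\bf Z}\times\{0,\dots,N\}$. Given a *terminal cost* $\phi:{\bf Z}\to{\bf R}$, put
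$$G(z)=\min_y\,[\,T_N(z,(y,N))+\phi(y)\,].$$
For a *tilt* $\rho\in(-\mu_1,\mu_1)$ we use two costs. The *linear* cost is $\phi(y)=-\rho y$. The *rough* cost is $\phi(y)=-\rho y+S(y)$, where $S$ is an independent two-sided random walk with $S(0)=0$ and step density $\frac12e^{-|s|}$. In both cases
$$D_x=G((0,0))-G((x,0))-\rho x$$
has mean zero.

**Theorem 1.** *Let $N=n$. The following hold uniformly for $\rho$ in compact subsets of $(-\mu_1,\mu_1)$.*

*(a) For the linear cost, ${\bf E}D_x^2\lesssim x$ for all $x\ge1$.*

*(b) For the rough cost, let $D'_x$ be an independent copy of $D_x$. For $1\le M\le n$ and $r>0$,*
$$\sum_{x=1}^M{\bf P}\big[|D_x-D'_x|\le r\big]\lesssim 1+r\sqrt M.$$

To describe curvature, put $\ell(v)=\mu((v,1))$ and $\Delta_v(t)=\ell(v+t)-\ell(v)-\ell'(v+)t$. We consider two conditions at $v$, each required for some $C$ and all small $|t|>0$:
$$\Delta_v(t)\le t^2\big|\log|t|\big|^{C},\tag{1.3}$$
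$$\Delta_v(t)\ge t^2\big|\log|t|\big|^{-C}.\tag{1.4}$$
Since $\ell$ is convex, (1.3) holds for Lebesgue almost every $v$.

**Theorem 2.** *If (1.3) holds, and so for almost every $v\in[-1,1]$, there is $C$ such that, as $n\to\infty$,*
$$\sup_{a\in{\bf R}}{\bf P}\big[|T(nu)-a|\le n^{1/3}\Lambda^{-C}\big]\to0,\qquad {\bf P}\big[h_n(u)\le n^{2/3}\Lambda^{-C}\big]\to0.$$
*In particular $\chi(u)\ge1/3$ and $\xi(u)\ge2/3$.*

**Theorem 3.** *If (1.3) and (1.4) hold, then w.o.p. $|T(nu)-n\mu(u)|\lesssim n^{1/3}$ and $h_n(u)\lesssim n^{2/3}$.*

**Theorem 4.** *Every subinterval of $[-1,1]$ on which $\ell$ is not affine contains a point $v$ satisfying (1.3) and (1.4), and there are infinitely many such points. For each of them there is $C$ such that, for large $n$,*
$$n^{2/3}\Lambda^{-C}\le{\rm Var}\,T(nu)\le n^{2/3}\Lambda^{C},\qquad {\bf P}\big[n^{2/3}\Lambda^{-C}\le h_n(u)\le n^{2/3}\Lambda^{C}\big]\to1.$$
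*Thus $\chi(u)=1/3$ and $\xi(u)=2/3$.*

**Remark 1.** In the terminology of Zhang (2007), these directions have $\kappa^+(u)=\kappa^-(u)=1/2$. They are dense whenever the shape is strictly convex, as announced by OpenAI (2026) for exponential weights. Our proofs do not use that work.

**Remark 2.** We do not prove (1.2) in every direction, or in a prescribed direction such as the axis. By Theorems 2 and 3, it holds wherever $\ell''$ exists and is positive.

**Remark 3.** Theorem 1 comes from two discrete heat inequalities for the law of $D_x$, with $x$ as the time variable. They were suggested by the integration by parts of Gu and Quastel (2024) for the KPZ equation. Two competing infections were used in this model by Häggström and Pemantle (1998), and modifications of weights by van den Berg and Kesten (1993). The passage from diffusive increments to exponents through a change of tilt follows Cator and Groeneboom (2006) and Balázs, Cator and Seppäläinen (2006); see also Alevy and Krishnan (2022). Lemma 1 is the usual crossing argument of Alm and Wierman (1999).

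## 2. Proof of Theorem 1.

We first fix conventions and recall some estimates. Tilts stay in a compact subinterval of $(-\mu_1,\mu_1)$, on which constants may depend. The symbol $\Pi$ denotes a quantity $C\Lambda^C$ that may change from line to line. Put $p=\lceil\Lambda^2\rceil$. By Markov's inequality, a bound in $L^{2p}$ holds w.o.p. after multiplication by $e$.

Estimates that hold w.o.p. are used simultaneously at all points within polynomial distance of the origin. Our random variables have polynomially bounded moments, so the exceptional events contribute negligibly to expectations. A *level* is a horizontal line of the lattice.

By (1.1), $\eta_e=-\log(1-F(\omega_e))$ is standard exponential, and $d\omega_e/d\eta_e\in[1/\lambda_1,1/\lambda_0]$. The results of Kesten (1993) and Alexander (1997) give
$${\bf P}\big[|T({\bf 0},z)-\mu(z)|\ge r\big]\le C\exp(-r^c)\qquad\text{for }r\ge|z|^{0.6};\tag{2.1}$$
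see Chapter 3 of Auffinger, Damron and Hanson (2017). Hence, for each fixed $\rho_1<\mu_1$, w.o.p.
$$T(z,z')\ge\rho_1|z-z'|-\Pi\qquad\text{for }z,z'\text{ on the same level.}\tag{2.2}$$

Call an edge *slow* if its weight is at least $a$. Counting paths, we fix $a>0$ so small that, with probability at least $1-C2^{-r}$, every self-avoiding path of $r$ edges from a given vertex has at least $r/2$ slow edges. Comparison with a vertical path now shows that the number $R$ of edges in the optimal path for $G(z)$ satisfies
$${\bf P}[R\ge r]\le C\exp(-r^c)\qquad\text{for }r\ge C(N+1).\tag{2.3}$$
Likewise, for $N\le n$, w.o.p. all paths whose cost is within $\Lambda^3$ of optimal stay within distance $Cn$ of their starting point.

Let $X^\phi(x)$ be the horizontal coordinate of the endpoint of an optimal path from $(x,0)$.

**Lemma 1.** *Fix $x<x'$. Put $I^\phi=G((x,0))-G((x',0))$ and $W(y)=T_N((x,0),(y,N))-T_N((x',0),(y,N))$. Then $W$ is nondecreasing and*
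$$W(X^\phi(x))\le I^\phi\le W(X^\phi(x')).\tag{2.4}$$
*Let $y'=X^{\phi'}(x)$, $y=X^\phi(x')$ and $A\ge0$. If $y'\ge y$, or if $(\phi-\phi')(y')\le(\phi-\phi')(y)+A$, then $I^\phi\le I^{\phi'}+A$. In particular, for each of our two costs, $I^\phi$ is nondecreasing in $\rho$.*

**Proof.** Two crossings of the strip whose endpoints are in opposite orders must meet. Exchanging their final parts shows that $W$ is nondecreasing. Using the optimal endpoint for one starting point as a trial endpoint for the other gives (2.4), which also settles the case $y'\ge y$. In the remaining case,
$$I^\phi\le T_N((x,0),(y',N))+\phi(y')-T_N((x',0),(y,N))-\phi(y).$$
Replacing $\phi$ by $\phi'$ on the right costs at most $A$ and gives a quantity at most $I^{\phi'}$. $\Box$

**The sliding coupling.** Let $a_1$ be any vertex of the strip, $a_2=a_1+(x,0)$, and $D_x=G(a_1)-G(a_2)-\rho x$. Fix $c\in{\bf R}$. Start infection 1 from $a_1$ at time $0$, and infection 2 from $a_2$ at time $c+\rho x$. A vertex $z$ is reached at time
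$$t(z)=\min\{T_N(a_1,z),\;c+\rho x+T_N(a_2,z)\},$$
and its *type* is the index of the smaller term. For almost every $c$ there are a.s. no ties. The fastest routes form a forest, and the type is constant along each route. An edge *belongs* to the type of its earlier endpoint.

The *value* of a path from $a_i$ to the top level is the sum of its starting time, passage time and terminal cost. The least value is
$$Z=G(a_1)-(D_x-c)_+.$$
We call the path attaining it the *winner*. All its vertices have the same type.

Fix an integer $d$ and build a second configuration $\tilde\omega$ as follows. Visit the vertices in order of increasing $t$, and at each one expose the incident edges not yet exposed. If an exposed edge $e$ belongs to type 1, write $\omega_e$ in position $e$. If it belongs to type 2, write $\omega_e$ in position $e+(d,0)$. If that position is already filled, write nothing. Positions that are never filled are called *fresh* and receive independent weights with law $F$.

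The next vertex and its type are determined by the weights already exposed. So each position is chosen before its weight is seen, and $\tilde\omega$ is i.i.d. with law $F$. (The same joint law is obtained by starting from an i.i.d. $\tilde\omega$, reading each weight from its position if that position is unread, and drawing it independently otherwise.)

Let $\tilde Z$ be the least value in $\tilde\omega$ when infection 2 starts from $a_2+(d,0)$ at time $c+\rho(x+d)$. For the linear cost, a path of type 1, or the translate of a path of type 2, keeps its value if all its weights were written. We have
$${\bf E}[Z-\tilde Z]={\bf E}(D_{x+d}-c)_+-{\bf E}(D_x-c)_+.$$
Since both increments have mean zero, convex $\psi$ of polynomial growth with locally Lipschitz derivative satisfy
$${\bf E}\psi(D_{x+d})-{\bf E}\psi(D_x)=\int\psi''(c)\,{\bf E}[Z-\tilde Z]\,dc.\tag{2.5}$$
Let ${\cal M}$ be the event that the optimal paths for $G(a_1)$ and $G(a_2)$ meet. By uniqueness, they coincide from their first common vertex on.

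**Lemma 2.** *For the linear cost, any $N\ge0$ and any $a_1$,*
$$\|D_x\|_{2p}^2\lesssim x\log(N+2).$$
*If $g=G((0,0))$ and $X=X^\phi(0)$, then for every real $y$,*
$$\|g-{\bf E}g\|_{2p}^2\lesssim\|X-y\|_{2p}\log(N+2).$$

**Proof.** Take $d=-1$. Call $(w,w')$ a *contact* if $w$ lies on the winner, $w'$ is a neighbor of $w$ of the other type, and $t(w')<t(w)$.

Suppose the weight of an edge $e$ of the winner is not written. Its position was then filled earlier by a unit translate $e'$ of $e$ belonging to the other type. The earlier endpoint $w'$ of $e'$ forms a contact with the corresponding endpoint of $e$. Therefore
$$\tilde Z-Z\le2\sum_{{\rm contacts}\ (w,w')}\omega^*(w'),$$
where $\omega^*(w')$ is the largest weight at $w'$.

Fix $(w,w')$ and the type of the winner, and condition on all weights except that of $b=\{w,w'\}$. At a contact the forest does not use $b$. So the contact occurs exactly when it occurs with $b$ deleted and $\omega_b>\theta$, where $\theta=t(w)-t(w')$ is computed with $b$ deleted. By (1.1),
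$${\bf E}_{\omega_b}[\omega^*(w');\,\omega_b>\theta]\le C\big(1+\omega^*(w')|_{\omega_b=\theta}\big)f(\theta).$$
Since $w$ and $w'$ have different types, $\theta$ is an affine function of $c$ with slope $\pm1$. We may therefore change the variable of integration in (2.5) from $c$ to $\omega_b=\theta$.

In the resulting configuration both infections reach $w$ at the same time. Thus $D_x=c$, and the two optimal paths first meet at $w$, one of them arriving through $b$. A given configuration arises in at most two ways. Let $\omega^\#$ be the largest weight within distance 2 of the optimal path from $a_1$. We have shown
$${\bf E}\psi(D_x)-{\bf E}\psi(D_{x-1})\le C\,{\bf E}\big[\psi''(D_x)(1+\omega^\#);\,{\cal M}\big].\tag{2.6}$$

The variable $\sup_e\omega_e/\log(2+{\rm dist}(e,a_1))$ has an exponential tail, so (2.3) gives $\|1+\omega^\#\|_{4p}\lesssim\log(N+2)$. Apply (2.6) to $\psi(s)=s^{2p}$, and write $m_x={\bf E}D_x^{2p}$ and $\pi_x={\bf P}[{\cal M}]$. Hölder's inequality gives
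$$m_x-m_{x-1}\lesssim m_x^{1-1/p}\,\pi_x^{3/(4p)}\log(N+2).$$
If $m_x\ge m_{x-1}$, the left side is at least $m_x^{1-1/p}(m_x^{1/p}-m_{x-1}^{1/p})$. Summing over $x$,
$$\|D_x\|_{2p}^2\lesssim\log(N+2)\sum_{j\le x}\pi_j^{3/(4p)}.$$
This proves the first claim.

For the second, take $a_1=(0,0)$. Paths that meet have the same endpoint, so $\pi_j\le2{\bf P}[|X-y|\ge j/2]$. By Markov's inequality the last sum is at most $C\|X-y\|_{2p}$. Finally $M^{-1}\sum_{x\le M}D_x\to g-{\bf E}g$ by the ergodic theorem, and Fatou's lemma applies. $\Box$

**Lemma 3.** *For either cost, with $N\le n$ and $a_1$ on the bottom level, w.o.p. $|D_x|\lesssim\sqrt x$ for $1\le x\le Cn$. Moreover, there is an integer $1\le m_0\lesssim1$ with the following property. W.o.p., every path from $a_1$ or $a_2$ to the top whose cost is within $\Lambda^3$ of optimal meets each level in a set of diameter at most $m_0$.*

**Proof.** For the linear cost the first claim follows from Lemma 2. For the rough cost, w.o.p. $|S(y)-S(y')|\lesssim|y-y'|^{1/2}$. Apply Lemma 1 with the linear costs of tilts $\rho\pm\epsilon$, where $\epsilon$ is a small multiple of $x^{-1/2}$ and $A=\Pi/\epsilon$.

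For the second claim, let $z'$ be the last visit of the path to a level, and $z$ an earlier visit. Let $G'$ be defined like $G$, using only the part of the strip on or above this level. After $z'$ the path stays in that part, and $G(z)\le G'(z)$. Hence
$$T(z,z')\le G'(z)-G'(z')+\Lambda^3\le|\rho||z-z'|+\Pi|z-z'|^{1/2}+\Lambda^3.$$
Together with (2.2) this gives $|z-z'|\lesssim1$. $\Box$

For the rest of this section we use the rough cost, with
$$N=n,\qquad a_1=(0,0),\qquad d=m:=5m_0,\qquad m\le x\le2n,\qquad\delta=\Lambda^{-2}.$$
Let ${\cal G}$ be the event that the nearly optimal paths of Lemma 3 have the stated property and stay within distance $Cn$ of the origin, and that, within distance $n^2$ of the origin,

- all weights are at most $\Lambda^2$;
- every self-avoiding path with at least $\Lambda^2$ edges has a slow edge.

This event does not involve $c$ and holds w.o.p.

We must also slide the terminal cost. By Lemma 1 there is $y^*=y^*(c)$, depending only on $\omega$ and $c$, such that the top vertices of type 1 are those with $y\le y^*$. Insert $m$ new independent steps, with sum $\zeta$, into $S$ at $y^*$. Thus
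$$\tilde S(y)=S(y)\quad(y\le y^*),\qquad\tilde S(y+m)=S(y)+\zeta\quad(y\ge y^*).$$
If $y^*=\pm\infty$, use the applicable formula with $\zeta=0$. The steps of $\tilde S$ are i.i.d. and independent of $\tilde\omega$, and ${\bf E}\tilde S(0)=0$. So (2.5) remains true when $\tilde Z$ is computed with $\tilde S$.

Let $Z_i$ be the least value of a path whose vertices all have type $i$. Let ${\cal B}={\cal B}(c)$ be the following event.

- The winner has type 1 and passes through a vertex $q$ of a lattice cycle with at most six edges.
- The other vertices of the cycle form a nonempty arc of type 1 and a nonempty arc of type 2, and all are reached by time $t(q)-20\delta$.
- The edge $\{z,z'\}$ joining these two arcs satisfies $\min\{t(z),t(z')\}+\omega_{\{z,z'\}}\le t(q)-20\delta$.

**Lemma 4.** *On ${\cal G}$,*
$${\bf E}[Z-\tilde Z\mid\omega,S]\ge\Pi^{-1}\big({\bf 1}\{|Z_1-Z_2|\le1\}+{\bf 1}_{\cal B}\big).$$

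**Proof.** Let $\gamma$ be a path of type 1 from $a_1$ to the top, with cost within $\Lambda^3$ of optimal. On level 0 it stays to the left of $a_2$. No vertex of type 2 lies to the left of all visits of $\gamma$ to its level. Otherwise the route from $a_2$ to that vertex, extended by two horizontal rays, would cross the strip from right to left without meeting $\gamma$.

Since $m>m_0$, it follows that all weights of $\gamma$ are written in their own positions. By the same argument, all weights of a nearly optimal path of type 2 are written in the translated positions. So $\tilde Z\le Z$ if the winner has type 1, and $\tilde Z\le Z+\zeta$ if it has type 2. The conditional expectation is therefore nonnegative. If $|Z_1-Z_2|\le1$, then $\tilde Z\le\min\{Z_1,Z_2+\zeta\}$, and the conditional expectation is at least a positive constant.

On ${\cal B}$, let $z$ be the endpoint of type 1 of the joining edge. Consider the route to $z$, followed by the arc of type 1 to $q$ and then the rest of the winner. This path has type 1 and is within $C\Lambda^2$ of optimal, so its weights are all written.

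The winner stays within $3m_0$ of $q$ on the levels met by the cycle. Hence the translate of the cycle by $(-m,0)$ contains no vertex of type 2. Consequently, each edge of the cycle keeps its weight if it belongs to type 1, and its position is fresh if it belongs to type 2.

Now go from $z$ to $q$ through the arc of type 2. Every edge of this detour is fresh, except possibly $\{z,z'\}$. With conditional probability at least $F(\delta)^5$ all its fresh weights are less than $\delta$. The detour then reaches $q$ by time $t(q)-15\delta$, so $\tilde Z\le Z-15\delta$. $\Box$

The next two lemmas show that these gains occur as often as the two infections tie. In both, $\beta:{\bf R}\to[0,1]$ is measurable and $\int\beta\le n$.

**Lemma 5.** ${\bf E}[\beta(D_x);{\cal M}^c]\le C\int\beta(c)\,{\bf P}[|Z_1-Z_2|\le1]\,dc$.

**Proof.** On ${\cal M}^c$ and at $c=D_x$, uniqueness shows that the endpoints of the two optimal paths have types 1 and 2 respectively. So $y^*(D_x)$ is finite. Fix an integer $k$, and condition on everything except the step $s=S(k+1)-S(k)$.

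There is a number $A$, not depending on $s$, such that $Z_1-Z_2=A-s-c$ whenever $y^*(c)=k$. On ${\cal M}^c\cap\{y^*(D_x)=k\}$ we thus have $D_x=A-s$. The contribution of this event is at most
$$\int\beta(c)\,{\bf 1}\{y^*(c)=k\}\,\tfrac12e^{-|A-c|}\,dc.$$
Since $e^{-|A-c|}\le C\,{\bf P}_s[|A-s-c|\le1]$, the lemma follows on taking expectations and summing over $k$. $\Box$

**Lemma 6.** ${\bf E}[\beta(D_x);{\cal M}]\lesssim\int\beta(c)\,{\bf P}[{\cal B}(c)]\,dc+n^{-20}$.

**Proof.** For a time $\tau$, call a vertex *settled* if it is reached before $\tau$, and *vacant* otherwise. Let ${\cal D}(w,\tau,c)$ be the event that $w$ is vacant, has settled neighbors of both types, and satisfies $\tau+G(w)\le Z$.

*Step 1: from a meeting point to ${\cal D}$.* On ${\cal M}\cap{\cal G}$ the two optimal paths first meet at a vertex $w\ne a_1,a_2$, entering it through distinct edges $e_1,e_2$. Fix these edges. Change variables from $(\omega_{e_1},\omega_{e_2})$ to $\tau=T_n(a_1,w)$ and $c=D_x$; the Jacobian is 1.

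Bound each of the two densities by $\lambda_1(1-F)$. This amounts to replacing the two weights by arbitrary larger ones. Doing so leaves $G(w)$ and the history before $\tau$ unchanged, and does not decrease $Z$. It therefore produces a configuration in ${\cal D}(w,\tau,c)$. Thus
$${\bf E}[\beta(D_x);{\cal M}]\le C\int\beta(c)\sum_{|w|\le Cn}\int_0^{n^2}{\bf P}[{\cal D}(w,\tau,c)\cap{\cal G}]\,d\tau\,dc+n^{-20}.\tag{2.7}$$
We now fix $(w,\tau,c)$ and turn each configuration in ${\cal D}(w,\tau,c)\cap{\cal G}$ into one in ${\cal B}(c)$.

*Step 2: choice of a cycle.* If $w$ has two settled neighbors of different types in perpendicular directions, take the unit square through these three vertices. Otherwise $w$ has opposite settled neighbors $w_1,w_2$ of types 1 and 2, and its other neighbors are vacant. Choose one of these, $w_3$, and put $s_i=w_i+w_3-w$.

- If $s_2$ is settled of type 1, take the square $(s_2,w_3,w,w_2)$.
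- Otherwise, if $s_1$ is settled of type 2, take the square $(s_1,w_3,w,w_1)$.
- Otherwise take the cycle $(w_1,w,w_2,s_2,w_3,s_1)$.

In every case the settled vertices of the cycle form one arc of each type. These are separated by two vacant arcs, one of which may be empty, each with at most three vertices.

Let $U$ be the set of vacant vertices of the cycle, and let $q$ minimize $G$ on $U$. Then $\tau+G(q)\le Z$. Let $\sigma$ be the optimal path for $G(q)$. It meets $U$ only at $q$, since $G$ decreases along it. Its vertices $z$ are vacant, since $t(z)\ge Z-G(z)\ge\tau$.

Let $e^*$ be the first slow edge of $\sigma$. Let $\sigma'$ be the part of $\sigma$ before $e^*$, or all of $\sigma$ if it has no slow edge. On ${\cal G}$ it has fewer than $\Lambda^2$ edges. Let $V$ consist of $U$ and the vertices of $\sigma'$.

*Step 3: the modification.* For an edge $e$ of the cycle put $\theta_e=(\tau-\min_{z\in e}t(z))_+$. Call $e$ *unfinished* if $\omega_e\ge\theta_e$. Every edge of the cycle that touches $U$ is unfinished. Make three changes.

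1. Resample each unfinished edge from $F$ conditioned on $\theta_e+[0,\delta]$, except for the two edges at $q$. For the one leading toward the arc of type 1 use $\theta_e+[25\delta,26\delta]$. For the other use $\theta_e+[50\delta,51\delta]$.
2. For every edge touching $V$ that lies on neither the cycle nor $\sigma$, add $100\lambda_1\delta$ to $\eta_e$. This raises its weight by at least $100\delta$.
3. Subtract $100\lambda_1\delta$ from $\eta_{e^*}$. If $\sigma$ has no slow edge, instead lower the terminal cost at its endpoint by $100\delta$. The amount $\delta'$ saved satisfies $100\delta\le\delta'\le C\delta$.

Only differences of terminal costs matter here, so the last alternative is a change of two steps of $S$.

The history before $\tau$ is unchanged. Any entry into $V$ other than along the cycle now occurs at time at least $\tau+100\delta$. So the vertices of $U\setminus\{q\}$ are reached along the cycle by time $\tau+2\delta$. The vertex $q$ is reached by type 1 at a time in $[\tau+25\delta,\tau+28\delta]$, and its neighbor of type 2 on the cycle could reach it at most $28\delta$ later. The path through $q$ and $\sigma$ has value at most
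$$\tau+28\delta+G(q)-\delta',\tag{2.8}$$
where $G$ still denotes the old function.

We claim that every path avoiding $q$ has value at least
$$\tau+100\delta+G(q)-\delta'.\tag{2.9}$$
We may assume that the path is self-avoiding, and consists of a route of the forest to a settled vertex followed by vacant vertices.

Suppose first that it meets $U$. It reaches its last vertex in $U$ no earlier than $\tau$, and from there it either stops or leaves through a raised edge. Since $q$ minimizes $G$ on $U$, (2.9) follows.

Suppose next that it avoids $U$. Then it uses no resampled edge, and its old value is at least $Z\ge\tau+G(q)$. If it uses the lowered terminal cost, or crosses $e^*$ in the direction of $\sigma$, it has entered $V$ through a raised edge. If it crosses $e^*$ backward, its old value is at least $Z+2a$. If it does none of these, its value has not decreased. This proves (2.9).

Thus the new winner passes through $q$. After $q$ it visits only vertices reached later than $q$, so it avoids the cycle and therefore follows $\sigma$. The new configuration lies in ${\cal B}(c)$.

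*Step 4: the cost.* The new configuration and $c$ determine $q$. Indeed, by (2.8) and (2.9), $q$ is the last vertex of the winner that can be reached from a neighbor of type 2 with delay at most $30\delta$. They therefore confine $w$ to a bounded set and $\tau$ to an interval of length $3\delta$. Given $w$ and $\tau$, they also determine the cycle, its unfinished edges and $\sigma$. Only the position of $e^*$ is unknown, and there are at most $\Lambda^2+1$ possibilities.

Fix all these data. Changes 2 and 3 are fixed translations of $O(\Lambda^2)$ coordinates by $O(\delta)$. They alter the density by a bounded factor. The thresholds $\theta_e$ are functions of the unmodified weights, and (1.1) gives
$${\bf P}[\omega_e\ge\theta]\le C\delta^{-1}{\bf P}\big[\omega_e\in\theta+s+[0,\delta]\big]\qquad(0\le s\le1).$$
So the image of ${\bf P}$, restricted to configurations with the given data, has density at most $C\delta^{-6}$ with respect to ${\bf P}$. Summing over the data,
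$$\sum_w\int{\bf P}[{\cal D}(w,\tau,c)\cap{\cal G}]\,d\tau\lesssim{\bf P}[{\cal B}(c)].$$
With (2.7), this proves the lemma. $\Box$

**Proof of Theorem 1.** Part (a) is contained in Lemma 2. For (b), note that the moments of $Z-\tilde Z$ are bounded polynomially in $n$, uniformly in $c$. Hence (2.5) and Lemmas 4–6 give
$${\bf E}\psi(D_{x+m})-{\bf E}\psi(D_x)\ge\Pi^{-1}{\bf E}\psi''(D_x)-n^{-10}\tag{2.10}$$
whenever $0\le\psi''\le1$ and $\int\psi''\le n$.

We may assume $r\le n/2$ and $M\ge m$. Let $\Psi''={\bf 1}_{[-r,r]}$ and $\Psi(0)=\Psi'(0)=0$. Put $A_x={\bf E}\Psi(D_x-D'_x)$. Apply (2.10) first to $D_x$ and then to $D'_x$, each time conditioning on the other variable. This gives
$$A_{x+m}-A_x\ge\Pi^{-1}{\bf P}[|D_x-D'_x|\le r]-2n^{-10}.$$
By Lemma 3, $0\le A_x\le2r{\bf E}|D_x|\lesssim r\sqrt x$. Sum over $m\le x\le M$. The terms with $x<m$ contribute at most $m\lesssim1$. $\Box$

## 3. Proofs of Theorems 2 and 3.

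We first relate the linear cost to the limit shape. In the strip of height $k$ and with the linear cost, write $g_k^\rho=G((0,0))$ and $X_k^\rho=X^\phi(0)$. Put
$$H(\rho)=\min_v[\ell(v)-\rho v],\qquad Y_k(\rho)=g_k^\rho-kH(\rho).$$
Call $(\rho,v)$ *conjugate* if $\rho$ is a subgradient of $\ell$ at $v$. If $(\rho_-,v_-)$ and $(\rho_+,v_+)$ are conjugate and $\rho_-\le\rho<\rho'\le\rho_+$, then
$$v_-\le\frac{H(\rho)-H(\rho')}{\rho'-\rho}\le v_+.\tag{3.1}$$
For any two tilts,
$$g_k^{\rho'}\le g_k^\rho-(\rho'-\rho)X_k^\rho.\tag{3.2}$$
In particular $X^\rho_k$ is nondecreasing in $\rho$.

Joining optimal paths in disjoint strips by a vertical edge gives ${\bf E}g^\rho_{k+k'+1}\le{\bf E}g^\rho_k+{\bf E}g^\rho_{k'}+{\bf E}\omega_e$. By (2.1) and $T_k\ge T$, the limit of ${\bf E}g_k^\rho/k$ is at least $H(\rho)$. Subadditivity therefore yields
$${\bf E}Y_k(\rho)\ge-C.\tag{3.3}$$

**Lemma 7.** *Let $(\rho_\pm,v_\pm)$ be conjugate, with $\rho_+-\rho_-\ge2\epsilon>0$. Put $\theta=v_+-v_-$ and $s=\epsilon^{-1}+\sqrt{n\theta}$.*

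*(a) If $\rho_-+\epsilon\le\rho\le\rho_+-\epsilon$, then $\|Y_k(\rho)\|_{2p}\lesssim s$ for $1\le k\le n$.*

*(b) Suppose $\rho_-+2\epsilon\le\rho\le\rho_+-2\epsilon$, and fix $K$. W.o.p. the following holds for every path $\gamma$ from ${\bf 0}$ to a point $(y',n)$ that stays within distance $n^2$ of the origin and satisfies $T(\gamma)-\rho y'\le nH(\rho)+\Lambda^Ks$. Each of its vertices $(y,k)$ with $0\le k\le n$ has*
$$|y-v_-k|\lesssim n\theta+s/\epsilon.$$

**Proof.** Let $\eta=\epsilon/p$, $J_j=[\rho_-+j\eta,\rho_+-j\eta]$ and $w_N=\max\{1,N/n\}^{3/4}$. Define
$$\sigma_j=\sup\big\{\|g_N^\rho-{\bf E}g_N^\rho\|_{2p}/w_N:\ N\ge1,\ \rho\in J_j\big\}.$$
Lemma 2 and (2.3) give $\sigma_0\lesssim\sqrt n$.

We control the mean by doubling, as in Howard and Newman (2001). Split the optimal path for $g_{2N}^\rho$ at its first and last visits $z=(y,N)$ and $z'=(y',N)$ to level $N$. Then
$$g_{2N}^\rho\ge g_N^\rho+[T(z,z')-\rho(y'-y)]+g(y'),$$
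where each $g(i)$, $i\in{\bf Z}$, is a translate of $g_N^\rho$. By (2.1) and (2.3), the bracket has mean at least $-C\log^C(N+2)$. A union bound gives
$$\Big\|\sup_i(1+|i|)^{-1/p}\,|g(i)-{\bf E}g_N^\rho|\Big\|_{2p}\le C\|g_N^\rho-{\bf E}g_N^\rho\|_{2p}.$$
So for $\rho\in J_j$,
$$2{\bf E}g_N^\rho-{\bf E}g_{2N}^\rho\le CN^{1/p}\sigma_jw_N+C\log^C(N+2)\lesssim(1+\sigma_j)w_N^{1.1}.$$

For $v$ conjugate to $\rho$, split the optimal path in the plane from ${\bf 0}$ to $(\lfloor vN\rfloor,N)$ at its last visit to level 0 and its next visit to level $N$. The same estimates show ${\bf E}g_N^\rho\le NH(\rho)+o(N)$. Hence
$${\bf E}Y_N(\rho)=\sum_{i\ge0}2^{-i-1}\big(2{\bf E}g^\rho_{2^iN}-{\bf E}g^\rho_{2^{i+1}N}\big).$$
With (3.3), we obtain
$$\|Y_N(\rho)\|_{2p}\lesssim(1+\sigma_j)w_N^{1.1}\qquad(\rho\in J_j).\tag{3.4}$$

For $\rho\in J_{j+1}$, apply (3.1), (3.2) and (3.4) with the tilts $\rho\pm\eta$. This gives
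$$\|X_N^\rho-v_-N\|_{2p}\lesssim N\theta+(1+\sigma_j)w_N^{1.1}/\eta.$$
Lemma 2 now yields $\sigma_{j+1}^2\lesssim n\theta+(1+\sigma_j)/\eta$, and thus $\sigma_{j+1}\le\sigma_j/2+\Pi s$. After $p$ steps $\sigma_p\lesssim s$, and (3.4) proves (a).

For (b), take two points at heights differing by $k\in[0,n]$ and horizontal displacement $y$. Split the optimal path between them at its last visit to the lower level and its next visit to the upper level. By (a) and (2.2), w.o.p. their passage time is at least $\rho'y+kH(\rho')-\Pi s$ for $\rho'\in\{\rho-\epsilon,\rho,\rho+\epsilon\}$. Use $\rho\pm\epsilon$ on the part of $\gamma$ before $(y,k)$, and $\rho$ on the remainder. We get
$$\pm\epsilon y\le k[H(\rho)-H(\rho\pm\epsilon)]+\Pi s,$$
and (3.1) completes the proof. $\Box$

For Gamma weights the next lemma is due to OpenAI (2026). Our proof uses the variance bound of Wehr and Aizenman (1990) and Newman and Piza (1995).

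**Lemma 8.** *On a neighborhood of $[-1,1]$, $\ell$ is $C^1$ and $|\ell'|<\mu_1$. It is not affine on $[-1,1]$.*

**Proof.** Suppose the subgradients at some $v$ contain a nondegenerate subinterval of $(-\mu_1,\mu_1)$, and let $\rho$ be its midpoint. By Lemma 7 with $\theta=0$, ${\rm Var}\,g_n^\rho\lesssim1$. Moreover, the optimal path $\gamma$ lies w.o.p. in a deterministic set $E$ of $\lesssim n$ edges. Integration by parts gives
$${\rm Cov}(g_n^\rho,\eta_e)={\bf E}[\eta_e\,\partial g_n^\rho/\partial\eta_e]\ge(\lambda_0/\lambda_1){\bf E}[\omega_e;e\in\gamma].$$
The sum over $E$ is at least $cn$. Bessel's inequality gives ${\rm Var}\,g_n^\rho\ge c^2n^2/|E|\ge n/\Pi$, a contradiction.

All subgradients lie in $[-\mu_1,\mu_1]$, and $\ell$ is even. Hence $\ell'(0)=0$, which implies $\ell(1)<2\mu_1$. The symmetry $\ell(v)=v\ell(1/v)$ gives $\ell'(1-)+\ell'(1+)=\ell(1)$, so $\ell'(1-)<\mu_1$. The first paragraph now excludes corners near $[-1,1]$. Finally $\ell'(1)=\ell(1)/2>0=\ell'(0)$. $\Box$

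From now on, intervals lie in a small fixed neighborhood of $[-1,1]$. For an interval $[v_-,v_+]$, put $\theta=v_+-v_-$ and $\rho_\pm=\ell'(v_\pm)$. Call the interval *$\epsilon$-flat at scale $n$* if
$$\rho_+-\rho_-\le\epsilon\le n^{-1/4}\qquad\text{and}\qquad n\theta\epsilon^2\ge\Lambda^{K_0}.$$
Here $K_0$ is a fixed constant, large enough for the next two lemmas.

**Lemma 9.** *For such an interval and $n/4\le k\le n$, w.o.p.*
$$X_k^{\rho_-+\Lambda^2\epsilon}\ge k(v_+-\theta/4),\qquad X_k^{\rho_+-\Lambda^2\epsilon}\le k(v_-+\theta/4).$$

**Proof.** By reflection it suffices to prove the first bound. Let $v_j$ be the largest point conjugate to $\rho_-+j\epsilon$, and put $A_j=k\epsilon^2(v_j-v_-)$. The $A_j$ are nondecreasing, $A_1\ge k\theta\epsilon^2\ge\Lambda^{K_0}/4$, and $A_j\le Cn$ for $j\le\Lambda^2$. So $A_{j+2}\le2A_j$ for some $1\le j\le C\Lambda$.

Apply Lemma 7(a) between the tilts $\rho_-$ and $\rho_-+(j+2)\epsilon$. It gives $|Y_k|\lesssim\epsilon^{-1}\sqrt{A_j}$ w.o.p. at both $\rho_-+j\epsilon$ and $\rho_-+(j+1)\epsilon$. By (3.1) and (3.2),
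$$\epsilon^2\big(X_k^{\rho_-+(j+1)\epsilon}-kv_-\big)\ge A_j-\Pi\sqrt{A_j}\ge\tfrac34A_j\ge\tfrac34k\theta\epsilon^2.$$
Monotonicity in the tilt finishes the proof. $\Box$

Let $D_x^\rho$ be the increment for the linear cost in the strip of height $n$. Let $\hat D_x^\rho$ be the increment for the rough cost in the strip of height $k=\lfloor n/3\rfloor$, with the same weights.

**Lemma 10.** *For an interval that is $\epsilon$-flat at scale $n$,*
$${\bf E}|D_x^\rho-\hat D_x^\rho|\lesssim\epsilon x\qquad\text{for }\rho_-\le\rho\le\rho_+,\ \ 1\le x\le\epsilon^{-2}.$$

**Proof.** Put $I^\rho=D_x^\rho+\rho x$ and $\hat I^\rho=\hat D_x^\rho+\rho x$. Both are nondecreasing in $\rho$ and have mean $\rho x$.

Both are also increments in the strip of height $k$. For $I^\rho$, split paths at their first visit to level $k$, and take as terminal cost the function $G((y,k))$ of the strip of height $n$. In either case the terminal cost has the form $\phi(y)=-\rho y+R(y)$, where w.o.p. $|R(y)-R(y')|\lesssim|y-y'|^{1/2}$. For $I^\rho$ this is Lemma 2.

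Write $X=X^\phi(0)$ and $X'=X_k^{\rho-\epsilon}$. Adding their two optimality inequalities gives $\epsilon(X'-X)\le R(X')-R(X)$. Together with the symmetric estimate, this shows that w.o.p.
$$X_k^{\rho-\epsilon}-\Pi\epsilon^{-2}\le X\le X_k^{\rho+\epsilon}+\Pi\epsilon^{-2}.$$

Take $\rho_1=\rho_+-2\Lambda^2\epsilon$ and $\rho_2=\rho_-+2\Lambda^2\epsilon$. Since $k\theta\ge\Lambda^{K_0}\epsilon^{-2}/4$, Lemma 9 shows that w.o.p. the endpoint for $I^{\rho_1}$ from $(x,0)$ is to the left of the endpoint for $\hat I^{\rho_2}$ from $(0,0)$. By Lemma 1, $I^{\rho_1}\le\hat I^{\rho_2}$ w.o.p. The means differ by at most $4\Lambda^2\epsilon x$, so ${\bf E}|I^{\rho_1}-\hat I^{\rho_2}|\lesssim\epsilon x$. Monotonicity in $\rho$ transfers this bound to the stated tilts. $\Box$

**Proof of Theorem 2.** Put $\rho=\ell'(v)$, $y_n=\lfloor vn\rfloor$ and $b=(y_n,n)$. By convexity, (1.3) gives $|\ell'(v+t)-\rho|\le|t|\,|\log|t||^C$. Fix any $K_1\ge K_0$ and put $\theta=n^{-1/3}\Lambda^{K_1}$. Both $[v-\theta,v]$ and $[v,v+\theta]$ are then $\epsilon$-flat at scale $n$, with $\epsilon=\theta\Lambda^C$.

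*Moving the endpoints.* Define
$$V(x,y)=T_n((x,0),(y,n))-\rho(y-x)\qquad\text{for }|x|,\,|y-vn|\le n\theta/5.$$
By Lemmas 1 and 9, w.o.p., for $x>0$ and $y$ in this range,
$$D_x^{\rho-\Lambda^2\epsilon}-\Lambda^2\epsilon x\le V(0,y)-V(x,y)\le D_x^{\rho+\Lambda^2\epsilon}+\Lambda^2\epsilon x.\tag{3.5}$$
The same holds for any two starting points in the range. After a rotation by $180^\circ$, it also holds for two endpoints. By Lemma 2, w.o.p. throughout the range,
$$|V(x,y)-V(x',y')|\lesssim(|x-x'|+|y-y'|)^{1/2}.\tag{3.6}$$

*Removing the strip.* Consider the optimal path in the plane from ${\bf 0}$ to $b$. Let $z$ be its last visit to level 0, and $z'$ its next visit to level $n$. Put $d=|z|+|z'-b|$. We have
$$\mu(z)+\mu(z'-z)+\mu(b-z')\ge\mu(b)+(\mu_1-|\rho|)d-C,$$
so (2.1) gives $d\le Cn^{0.6}$ w.o.p. Then (2.2) and (3.6) give
$$T({\bf 0},b)=T({\bf 0},z)+T_n(z,z')+T(z',b)\ge T_n({\bf 0},b)+cd-\Pi\sqrt d-\Pi.$$
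It follows that w.o.p.
$$d\lesssim1,\qquad 0\le T_n({\bf 0},b)-T({\bf 0},b)\lesssim1.\tag{3.7}$$
The parts of the path before $z$ and after $z'$ thus have $\lesssim1$ edges.

*The passage time.* Let $T^{(x)}=T((x,0),b+(x,0))$, which has the law of $T(nu)$. For $1\le x\le\epsilon^{-2}$, (3.7) shows that w.o.p., up to an error $\Pi$,
$$T^{(0)}-T^{(x)}=[V(0,y_n)-V(x,y_n)]+[V(x,y_n)-V(x,y_n+x)].$$
The two outer quantities in (3.5) also enclose $D_x^\rho$, and their means differ by $2\Lambda^2\epsilon x$. By Lemma 10, the first bracket is therefore within $\Pi\epsilon x$ of $\hat D_x^\rho$ in $L^1$.

After a rotation by $180^\circ$, the second bracket is within the same distance of $-\hat D'_x$. Here $\hat D'_x$ is a copy of $\hat D_x^\rho$ built from the top third of the strip and an independent walk. In particular it is independent of $\hat D^\rho_x$.

Put $M=\lfloor\epsilon^{-2}\Lambda^{-4K}\rfloor$ and $r=\epsilon^{-1}\Lambda^{-3K}$. Theorem 1(b) and Markov's inequality give
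$$\frac1M\sum_{x=1}^M{\bf P}\big[|T^{(0)}-T^{(x)}|\le r\big]\lesssim\frac1M+\frac r{\sqrt M}+\frac{1+\epsilon M}r.$$
Choose $K$ so large that this bound is $o(1)$. For any interval $J$ of length $r$,
$${\bf P}[T(nu)\in J]^2\le{\bf E}\Big(\frac1M\sum_{x=1}^M{\bf 1}\{T^{(x)}\in J\}\Big)^2\le\frac1M+\frac2M\sum_{x=1}^M{\bf P}\big[|T^{(0)}-T^{(x)}|\le r\big].$$
So $Q:=\sup_J{\bf P}[T(nu)\in J]\to0$. This is the first assertion.

*The transversal fluctuation.* Let $r_0=r^2\Lambda^{-K'}$ and $x_j=j\lceil4r_0\rceil$ for $0\le j<\Lambda$. The tubes of radius $r_0$ around the lines $(x_j,0)+{\bf R}u$ are disjoint. Let $\hat T_j$ be the version of $T^{(x_j)}$ restricted to the $j$th tube; these variables are i.i.d. Let $E_j$ be the event that the optimal path for $T^{(x_j)}$ stays in its tube.

For $K'$ large, (3.6) and (3.7) give $|T^{(x_i)}-T^{(x_j)}|\le r$ w.o.p. Partition ${\bf R}$ into consecutive intervals $J_l$ of length $r$, and put $\nu_l={\bf P}[\hat T_0\in J_l]$. Since $\hat T_i=T^{(x_i)}$ on $E_i$, for $i\ne j$ we have
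$${\bf P}[E_i\cap E_j]\le\sum_{|l-l'|\le1}\min\{Q,\nu_l\nu_{l'}\}+o(1)\le3\sqrt Q+o(1).$$
The second moment of $\sum_j{\bf 1}_{E_j}$ now gives
$${\bf P}[h_n(u)\le r_0]^2\le\Lambda^{-1}+3\sqrt Q+o(1)\to0.\qquad\Box$$

**Proof of Theorem 3.** By convexity, (1.4) gives $|\ell'(v+t)-\rho|\ge|t|\,|\log|t||^{-C}$. Apply Lemma 7 with $\epsilon=n^{-1/3}$ and $\rho_\pm=\rho\pm2\epsilon$. Then $v_+-v_-\lesssim n^{-1/3}$ and $s\lesssim n^{1/3}$. So w.o.p.
$$|g_n^\rho-nH(\rho)|\lesssim n^{1/3},\qquad|X_n^\rho-vn|\lesssim n^{2/3}.$$
Choose $K_1$ in the preceding proof so large that $X_n^\rho$ lies in the range of (3.6). Since $V(0,X_n^\rho)=g_n^\rho$ and $H(\rho)+\rho v=\mu(u)$, (3.6) and (3.7) give $|T(nu)-n\mu(u)|\lesssim n^{1/3}$.

Lemma 7(b) therefore applies to the optimal path for $T(nu)$. It bounds the deviation by $\Pi n^{2/3}$ between levels 0 and $n$. Outside these levels, the path stays within $\Pi$ of its endpoints by (3.7). $\Box$

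## 4. Proof of Theorem 4.

A general convex function need not satisfy (1.3) and (1.4) at any point; a piecewise linear function is an example. We rule out such behavior by estimating the same fluctuation from two different intervals. The point of the next lemma is that it includes the endpoints of the interval.

**Lemma 11.** *Let $v\in[v_-,v_+]$ and $\rho=\ell'(v)$.*

*(a) If $\epsilon=\rho_+-\rho_->0$ and $n\theta\epsilon^2\le1$, then ${\bf E}|Y_n(\rho)|\lesssim1/\epsilon$.*

*(b) If the interval is $\epsilon$-flat at scale $n$, then ${\bf E}|Y_n(\rho)|\ge1/(\Pi\epsilon)$.*

**Proof.** (a) Let $\rho_0=(\rho_-+\rho_+)/2$. Lemma 7, with $\epsilon/4$ in place of $\epsilon$, gives ${\bf E}|Y_n(\rho_0)|\lesssim\epsilon^{-1}$. It also gives ${\bf E}|X_n^{\rho_0}-v_-n|\lesssim\epsilon^{-2}$. By (3.1) and (3.2),
$$Y_n(\rho)\le Y_n(\rho_0)+\epsilon|X_n^{\rho_0}-v_-n|+n\theta\epsilon.$$
So the positive part of $Y_n(\rho)$ has mean $\lesssim1/\epsilon$. By (3.3), so does the negative part.

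(b) Take $M=\lfloor\epsilon^{-2}\Lambda^{-4K}\rfloor$ and $r=\epsilon^{-1}\Lambda^{-3K}$ with $K$ large. By Theorem 1(b), some $x\le M$ satisfies ${\bf P}[|\hat D_x^\rho-\hat D'_x|\le r]\le1/2$, where $\hat D'_x$ is an independent copy. Hence ${\bf E}|\hat D_x^\rho|\ge r/4$. Lemma 10 gives ${\bf E}|D_x^\rho|\ge r/8$, and ${\bf E}|D_x^\rho|\le2{\bf E}|Y_n(\rho)|$. $\Box$

Suppose that two intervals have a common point. If the first satisfies (a) with parameter $\epsilon$, and the second satisfies (b) with parameter $\epsilon'$ at the same scale $n$, then
$$\epsilon\lesssim\epsilon'.\tag{4.1}$$

**Proof of Theorem 4.** Let $J_0\subset[-1,1]$ be a closed interval of length $\theta_0$ on which $\ell'$ increases by $\epsilon_0>0$. The increments of $\ell'$ over its two halves add up to $\epsilon_0$. Since $\ell'$ is continuous, the intermediate value theorem gives a subinterval of length $\theta_0/2$ on which the increment is exactly $\epsilon_0/2$.

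Repeating this, we obtain nested closed intervals $J_j$ of length $2^{-j}\theta_0$ and increment $2^{-j}\epsilon_0$. Let $v$ be their common point. We claim that, for a large constant $K$ and all small $t>0$, with $L=\log(1/t)$,
$$tL^{-K}\le|\ell'(v\pm t)-\ell'(v)|\le tL^K.\tag{4.2}$$
We treat the plus sign; the other case is the same. The exponents in (4.1) do not depend on $K$.

Suppose the lower bound fails. Put
$$\epsilon'=tL^{-K},\qquad n=\lceil t^{-3}L^{2K+K_0+1}\rceil.$$
For small $t$ we have $\Lambda\asymp L$, and $[v,v+t]$ is $\epsilon'$-flat at scale $n$. Choose the least $j$ with $n8^{-j}\theta_0\epsilon_0^2\le1$. Then $J_j$ satisfies Lemma 11(a), with increment of order $n^{-1/3}$. By (4.1),
$$tL^{-(2K+K_0+1)/3}\le CL^C\,tL^{-K}.$$
This is false for large $K$ and small $t$.

Suppose the upper bound fails. By continuity, there is $t'\le t$ such that $\ell'$ increases by exactly $\epsilon=tL^K$ on $[v,v+t']$. Put $n=\lfloor t^{-3}L^{-2K}\rfloor$, so that this interval satisfies Lemma 11(a). Choose the largest $j$ with $n8^{-j}\theta_0\epsilon_0^2\ge\Lambda^{K_0}$. Then $J_j$ is $\epsilon'$-flat at scale $n$, with $\epsilon'=2^{-j}\epsilon_0\lesssim n^{-1/3}$. By (4.1),
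$$tL^K\le CL^C\,tL^{2K/3}.$$
This too is false for large $K$ and small $t$, which proves (4.2).

Integrating (4.2) gives (1.3) and (1.4) at $v$. By Lemma 8, $\ell'$ is continuous and nonconstant on $[-1,1]$. Hence there are infinitely many disjoint choices of $J_0$, and so infinitely many such points. At each of them, Theorem 2 gives the lower bounds on the variance and on $h_n(u)$, and Theorem 3 gives the upper bounds. $\Box$
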